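\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The closed $4$-manifolds with odd type\\ generalized complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed connected oriented $4$-manifold has a generalized complex structure of odd type if and only if $\chi+\sigma\equiv\chi-\sigma\equiv0\pmod 4$ and, in case its intersection form is definite, $\chi=0$. The twisting $3$-form can be prescribed arbitrarily. The same conditions decide the existence of a transversely holomorphic $2$-foliation. In particular, both structures exist on the $K3$ surface.
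\end{abstract}

\section{Introduction}

Generalized complex structures [15, 13] interpolate between symplectic and complex structures. On a connected $4$-manifold they come in two kinds. Those of even type include the symplectic and the complex ones. Those of odd type have type one everywhere, and they are the subject of this paper.

Chen and Nie [7] showed that a closed orientable $4$-manifold carries an odd type structure, for some twisting form $H$, exactly when it has a transversely holomorphic $2$-foliation. This leaves open which manifolds have such a foliation. The examples in [1, 7] are surface bundles over surfaces and circle bundles over $3$-manifolds with a transversely holomorphic flow. By Brunella and Ghys [5, 11], these $3$-manifolds form a short list. Bailey, Cavalcanti and Gualtieri [2] proved that the $4$-manifolds with a type one generalized Calabi--Yau structure are the oriented bundles over $T^2$. They also pointed out the congruences imposed on any type one structure by its plane field.

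We solve the existence problem completely. Write $\chi$ and $\sigma$ for the Euler characteristic and the signature, and count the zero form as definite.

\begin{thm}
Let $M$ be a closed connected oriented smooth $4$-manifold and $H$ any closed real $3$-form on $M$. The following are equivalent.
\begin{enumerate}
\item[(1)] $M$ has an $H$-integrable generalized complex structure of odd type.
\item[(2)] $M$ has a transversely holomorphic $2$-foliation.
\item[(3)] $\chi+\sigma\equiv\chi-\sigma\equiv 0\pmod 4$, and $\chi=0$ if the intersection form of $M$ is definite.
\end{enumerate}
Moreover, let $TM=F\oplus N$ be a splitting into oriented plane fields. There is a structure as in (1) whose foliation has tangent and normal bundles isomorphic to $F$ and $N$ if and only if $e(N)^2=0$.
\end{thm}

Thus Bott's vanishing theorem [4] is the only obstruction beyond the existence of a plane field. The fundamental group and the smooth structure impose no further condition, and one can always take $H=0$.

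\begin{cor}
A closed simply connected $4$-manifold has an odd type generalized complex structure if and only if $b_2^+$ and $b_2^-$ are both odd. A closed oriented hyperbolic $4$-manifold has one if and only if $4$ divides $\chi$.
\end{cor}

\begin{cor}
Every closed oriented $4$-manifold that is a circle bundle over a $3$-manifold, or that fibres over the circle, has an odd type generalized complex structure.
\end{cor}

Chen and Nie asked whether a transversely holomorphic $2$-foliation on $S^1\times Y^3$ forces $Y$ to have a transversely holomorphic flow [7, Remark 3]. By Corollary 1.3 and [5, 11], every closed oriented hyperbolic $Y$ is a counterexample.

The proof has two parts. First we show that a surface satisfying the two obvious numerical conditions can be made transverse, provided the foliation contains a configuration that we call a reservoir. We concentrate the failure of transversality in small discs, in the spirit of the wrinkles of Eliashberg and Mishachev [9]. We carry these discs along the leaves to the reservoir and push them across solid tori there, much as in Alexander's braiding of knots.

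Second, we build a model foliation with reservoirs and reach $M$ from it by a branched cover and by surgeries on transverse tori. This uses Wall's stable classification, and the relation between surgery on loops and surgery on tori exploited by Baykur and Sunukjian [3].

The paper is organized as follows. In Section 2 we describe the surgeries, define reservoirs and prove the transversality theorem. In Section 3 we pass from foliations to generalized complex structures with prescribed $H$, construct the model and prove Theorem 1.1.

\section{Reservoirs and transverse surfaces}

All manifolds are smooth and oriented. A \emph{foliation} means a transversely holomorphic $2$-foliation of a $4$-manifold. Locally it is given by a submersion $z$ to $\C$, and we call the image of a set under $z$ its \emph{shadow}. The normal bundle $N$ is a complex line bundle. We orient the tangent bundle $F$ of the leaves by $TM\cong F\oplus N$, and put $f=e(F)$ and $n=e(N)$.

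A surface transverse to the leaves inherits a complex structure. An oriented surface is \emph{positive} at a point if it is transverse there and has the complex orientation. A transverse hypersurface is cut by the leaves into curves, which we call its \emph{lines}. A \emph{graph neighbourhood} is a regular neighbourhood $U$ of a finite graph. Every surface can be isotoped off $U$, and $H^2(M;\Z)\to H^2(M\setminus U;\Z)$ is injective.

\begin{defn}
A foliation of a closed connected manifold is \emph{good} if all leaves are dense, apart from finitely many compact ones, and some dense leaf contains a loop with contracting holonomy.
\end{defn}

Our transverse tori always have trivial normal bundle. Such a torus $T$, with flat coordinate $\zeta$, has a neighbourhood $T\times D^2$ in which the foliation is defined by $d\zeta$.

\begin{lem}
Let $T$ be a transverse torus.
\begin{enumerate}
\item[(a)] The foliation outside $T\times D^2$ extends over any manifold obtained by regluing $T\times D^2$.
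\item[(b)] The foliation can be changed inside $T\times D^2$ so that, over a diameter of $D^2$, it is a flat $T$-bundle whose holonomy is any given translation.
\end{enumerate}
In both cases every leaf in the new piece reaches its boundary, except for at most two tori. If the foliation was good and $T$ missed its compact leaves, the new foliation is good.
\end{lem}

\begin{proof}
Let $\omega=a_1d\theta_1+a_2d\theta_2+a\,d\varphi$ be a constant complex form of real rank two on $T^2\times\partial D^2$, where $w=re^{i\varphi}\in D^2$. If $a=0$, it extends as a product. Otherwise use the closed form $\omega-ia\kappa(r)\,dr/r$, where $\kappa=1$ near $0$ and $\kappa=0$ near $1$. Near the core it has the local first integral $w\exp(i(a_1\theta_1+a_2\theta_2)/a)$, which is a submersion. So the foliation extends, with the core as a leaf. It is transverse to the levels $r>0$, so all other leaves reach the boundary. This proves (a).

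For (b), take points $p_\pm$ on opposite sides of the diameter. Let $\eta$ be a closed real form on $D^2\setminus\{p_\pm\}$ that vanishes near $\partial D^2$ and is $\pm$ the angular form near $p_\pm$. Use $d\zeta+b\eta$ with $b\in\C$, and fill in near $p_\pm$ as above. The holonomy along the diameter is translation by $\pm2\pi b$.

Each old leaf loses a locally finite family of disjoint discs. It therefore stays connected, and its loops can be pushed off these discs. The last assertion follows.
\end{proof}

We call the modification (b) a \emph{plug}. We can also form the \emph{sum} of two foliations along two biholomorphic framed transverse tori, by removing product neighbourhoods and gluing their boundaries.

Let $c$ be an embedded loop in a leaf with linear holonomy $e^L$, where $\operatorname{Re}L\neq0$. It has coordinates $(s,y,z)\sim(s+1,y,e^Lz)$, and $(s,y,e^{-Ls}z)$ identifies a neighbourhood with $S^1\times D^3$. Put
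\[
V(c)=\{y=0,\ |e^{-Ls}z|\le \text{const}\},\qquad T(c)=\partial V(c).
\]
Then $T(c)$ is the product of $S^1$ with an unknot. It is transverse, is framed by $\partial_y$, and is biholomorphic to $\C^*/e^L=\C/\langle2\pi i,L\rangle$. The class $2\pi i$ bounds in $V(c)$, and the class $L$ is parallel to $c$.

Let $I$ be the mapping torus of the automorphism
\[
\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix}
\]
of $T^3$. This is an Inoue surface [16]. The characteristic polynomial $x^3-2x^2+x-1$ is irreducible and has a root $e^\ell$ with $\ell\approx-0.281+1.408i$. The complex eigencoordinate defines a foliation of $I$. Its leaves contain the lines of the real eigendirection, so they are dense. The zero section $c_0$ has holonomy $e^\ell$. Surgery on $c_0$ gives a Cappell--Shaneson sphere, which is diffeomorphic to $S^4$ for both framings, by Akbulut--Kirby and Gompf; see [12].

From now on we fix
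\[
L=-4\pi^2/\ell\approx5.39+26.97i,\qquad \lambda=e^L .
\]
Thus $|\lambda|>200$ and $\lambda$ is not real. Let $\mu$ and $\gamma$ be the classes $2\pi i$ and $L$ on $\C^*/\lambda$. Multiplication by $2\pi i/L$ identifies $\C^*/\lambda$ with $T(c_0)$, so that $\gamma$ bounds in $V(c_0)$ and $\mu$ is parallel to $c_0$. We can therefore form the sum with $I$ along any framed transverse torus $T\cong\C^*/\lambda$. We call it the \emph{Inoue sum}. If $T$ misses the compact leaves, it preserves goodness and creates no compact leaf.

\begin{lem}
(a) If $c$ has holonomy $\lambda$, the Inoue sum along $T(c)$ replaces the neighbourhood $S^1\times D^3$ of $c$ by $(D^2\times S^2)\#(S^1\times S^3)$. The same manifold results from a single surgery on $T(c)$.

(b) Suppose that $T$ bounds a solid torus $V$ with meridian $\gamma$, and that $\mu$ is null-homotopic in an open set $U\supset V$. Frame $T$ with one twist along $\gamma$ relative to $V$. Then the Inoue sum is diffeomorphic to the original manifold, by the identity outside $U$.
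\end{lem}

\begin{proof}
The exterior of an unknot in $S^3$ is a solid torus. Hence the exterior of $T(c_0)$ in $I$ is a copy of $T^2\times D^2$, with $\gamma$ bounding the disc, in which a neighbourhood of a loop parallel to $\mu$ has been replaced by the exterior of $c_0$. Let $M'$ be the result of the torus surgery that makes $\gamma$ bound. If $\mu$ is null-homotopic in $M'$, its exterior is $M'\#(D^2\times S^2)$. The Inoue sum is then the connected sum of $M'$ with the Cappell--Shaneson sphere, which is $M'$.

In (a), $M'$ is obtained by gluing the exterior of $c$ to the exterior of a loop parallel to $\gamma$ in a union of two copies of $T^2\times D^2$. The curve $\mu$ bounds in one copy and $\gamma$ in the other. The union is thus $S^1\times S^3$, and both curves are null-homotopic in it. In (b), a neighbourhood of $V$ is $S^1\times D^3$. The surgery is the product of $S^1$ with $\pm1$ surgery on an unknot, which does not change $D^3$.
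\end{proof}

Let $J(u)=u+1/u$ and $\Delta=\{|z|\le6\}$. Let
\[
A=\{u\in\C:\ |u|\le5,\ \operatorname{dist}(u,[-1,1])\ge1/2\},
\]
with its inner boundary slightly smoothed. This annulus embeds in $\C^*/\lambda$ with core $\mu$, and $J$ immerses it in $\Delta$. If $u$ and $1/u$ both lie in $A$, then $u$ is not real.

\begin{defn}
A \emph{reservoir} consists of a flow box $B=\Delta\times[0,1]^2$ with coordinates $(z,t,y)$, three transverse tori $E_0,E_1,E_2$, and a solid torus $V$. The last four are pairwise disjoint. Writing $\xi_i$ for a nonzero holomorphic vector field on $E_i$, we require the following.
\begin{enumerate}
\item[(R1)] $E_1$ and $E_2$ each cross $B$ in one disc $\Delta\times\{\text{interior point}\}$, on which $\xi_1=(z-10)\partial_z$ and $\xi_2=(z+10)\partial_z$.
\item[(R2)] $E_0\cap B=\Delta_0\times\{\text{point}\}$ lies in the face $y=0$, where $\Delta_0\subset\Delta$ is a round disc on which $\xi_0$ is not polynomial.
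\item[(R3)] $T=\partial V$ is transverse and is identified with $\C^*/\lambda$ so that $\gamma$ bounds in $V$. The intersection $V\cap B$ is $A\subset T$. It lies in the interior of the face $y=1$ as $\{(J(u),t(u),1)\}$, where $t(u)>t(1/u)$ whenever $u,1/u\in A$ and $\im u>0$.
\end{enumerate}
\end{defn}

The tori $E_i$ serve to produce holonomy. The next lemma is the usual argument of Anders\'en--Lempert theory; compare [10].

\begin{lem}
Let $O\subset\operatorname{int}\Delta_0$ be a closed disc with analytic boundary, and let $\phi$ be a univalent map from a neighbourhood of $O$ to $\operatorname{int}\Delta$. Then $\phi$ is a uniform limit near $O$ of finite compositions of flows of complex multiples of $\xi_0$, taken inside $\Delta_0$, and of $\xi_1,\xi_2$, taken inside $\Delta$.
\end{lem}

\begin{proof}
Consider the holomorphic fields on $\operatorname{int}\Delta_0$ all of whose complex multiples have flows approximable in this way on compact sets. By the product formulas for sums and brackets, they form a closed complex Lie algebra. It contains the affine fields, so it is invariant under the rotations of $\Delta_0$. Hence it contains each term of the Taylor series of $\xi_0$. Infinitely many terms are nonzero, and brackets with $\partial_z$ then give all polynomial fields.

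If $\phi$ has values in $\operatorname{int}\Delta_0$, join it to the inclusion through univalent maps. By Runge's theorem the velocity of this path can be approximated by polynomial fields, piecewise constant in time. This proves the lemma for such $\phi$. A general $\phi$ is a map of this kind followed by a homothety, and the homothety is approximated inside $\Delta$ using $\xi_1$ and $\xi_2$.
\end{proof}

We now prove the main result of this section.

\begin{thm}
Let $M$ have a good foliation, with a reservoir inside a graph neighbourhood $U$ that misses the compact leaves. Let $S$ be a closed oriented embedded surface that misses $U$ and the compact leaves. Assume that each component $S_i$ satisfies
\begin{equation}
n\cdot S_i=\chi(S_i),\qquad f\cdot S_i=S_i\cdot S_i .
\end{equation}
Then $M$ has a good foliation transverse to $S$, with the same classes $f$ and $n$, whose new compact leaves lie in $U$. A given second reservoir, disjoint from $U\cup S$, remains a reservoir for the new foliation.
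\end{thm}

\begin{proof}
We use two standard facts.
\begin{enumerate}
\item[(F1)] Two systems of disjoint discs in a $3$-ball with the same boundary link become isotopic rel boundary when pushed into the $4$-ball [17].
\item[(F2)] Suppose that two positive parts of a surface are joined by a cylinder of transverse circles with a common shadow, and that they lie on opposite sides of this shadow. Then a small perturbation makes the union positive. Indeed, displace the circles sideways by a strictly monotone amount and round the corners.
\end{enumerate}

\emph{Step 1. Reduction to negative annuli.} In this step we treat each component in a small neighbourhood of itself. Choose a graph in $S$ whose complement is a disc. Make $S$ positive at the vertices, make the edges transverse by general position, and rotate $S$ about each edge. Then $S$ is positive outside the interior of a disc $W$.

Let $Y$ be a nowhere zero section of $F$ near $W$. It is normal to $S$ along $\partial W$. The obstruction to extending $Y|_{\partial W}$ as a normal field over $W$ is $S\cdot S-f\cdot S=0$. Since $\pi_2(S^3)=0$, such an extension is homotopic to $Y$ rel boundary through nowhere zero fields. Under this hypothesis, the normal deformation theorem of Rourke and Sanderson [18], in its relative form, gives a small isotopy rel boundary after which $Y$ is nowhere tangent to $W$. Then $W$ lies in a $3$-ball $Q_0$ transverse to $Y$. The flow of $Y$ gives a collar $Q_0\times[0,1]$ that meets $S$ only in $Q_0\times\{0\}$.

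The unknot $\partial W\subset Q_0$ is nowhere tangent to the lines. Its writhe, that is, its linking number with its push-off along the lines, is zero, because $W$ is transverse to the lines along $\partial W$. Its rotation number in a trivialization of $N|_{Q_0}$ is $n\cdot S-\chi(S)+1=1$.

We claim that $\partial W$ is isotopic, through knots nowhere tangent to the lines, to the boundary of a small positive disc. First shrink it into a flow box. Whenever the isotopy would remove a kink, keep a tiny kink instead. Whenever it would create one, create a tiny cancelling kink with it. Then apply Trace's theorem [20]: two diagrams of one knot with equal writhes and rotation numbers are related by the second and third Reidemeister moves. This proves the claim. By (F1) we may replace $W$ by the trace of this isotopy in $Q_0\times[0,1]$, capped by the small disc.

Near each knot of the isotopy choose coordinates $(x,r,t)$, where the knot is $\{r=t=0\}$ and the lines are the $t$-curves. Choose the sign of $r$ so that a trace is positive when $r$ increases. Subdivide the isotopy so that each knot is a small graph over the preceding one. Pass to the next knot by first increasing $r$, then decreasing $r$ within a single level of the collar until it is below the graph, and then increasing $r$ up to the graph.

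The surface is now positive except near finitely many transverse annuli. These have disjoint thin neighbourhoods $R\times D^2$, foliated by the discs, which we call \emph{blocks}. Here $R$ is a closed annulus with coordinates $(x,r)$ that contains $S^1\times[0,1]$ in its interior. Let $\theta$ be the angle on $\partial D^2$. The surface meets a block in the product of $S^1$ with an unknotted arc, which enters at $(r,\theta)=(1,0)$ and leaves at $(0,\pi)$.

\medskip
\emph{Step 2. Disjoint paths to the reservoir.} Thicken $E_0$ to a foliated product $\hat E_0=E_0\times I_0\times[-1,0]$ that meets $B$ in $\Delta_0\times I_0\times\{0\}$, for a small $t$-interval $I_0$. Thicken $T$ to $\hat T\cong T\times D^2$, meeting $B$ in the small $t$-translates $A+s$ of $A$. Let $K$ be the union of $S$, the blocks, $B$, $\hat E_0$, $E_1$, $E_2$, $\hat T$, and the box and the four transverse tori of the second reservoir. Let
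\[
Q=\bigcup\,(\operatorname{int}R\times\partial D^2)\setminus S,\qquad Q'=E_0\times\operatorname{int}I_0\times\{-1\}.
\]
Then $M^\circ=(M\setminus K)\cup Q\cup Q'$ is a manifold with transverse boundary $Q\cup Q'$. Each leaf of $M$ meets $K$ in a locally finite disjoint union of points and discs, which does not disconnect it. The leaves through $Q$ are dense. Hence each point of $Q$ is joined to $Q'$ in its leaf of $M^\circ$.

Give the double of $M^\circ$ a complete metric invariant under reflection. The leaves of $M^\circ$ are then complete with geodesic boundary. So each $q\in Q$ has a shortest leafwise path to $Q'$. This is a geodesic normal to $Q'$, transverse to $Q$, and otherwise interior. Let $\Omega\subset Q$ be the set of points for which it is unique and $q$ is not a focal point.

The set $\Omega$ is open, by the inverse function theorem and because shortest paths from nearby points converge to the unique one from $q$. It is also dense in each line. Indeed, the focal points have measure zero in the line, by Sard's theorem. The distance to $Q'$ is Lipschitz along the line, and wherever it is differentiable the first variation formula determines the shortest path. Shortest paths from distinct points of $\Omega$ are disjoint and have no focal points. They therefore form an embedded product $\Omega\times[0,1]$, by which we identify $\Omega$ with an open subset of $Q'$.

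\medskip
\emph{Step 3. Reduction to small discs.} Call the intervals $i\pi+1<\theta<i\pi+2$ \emph{windows}. By Step 2 and compactness, there are finitely many boxes $G_\alpha\subset\Omega$, each within a window, whose interiors meet every window over every point of $S^1\times[0,1]$ in every block. We choose them so that in $Q'$ each is the product of a disc and a $t$-interval. We take these intervals pairwise disjoint, and each disc small enough to have a translate inside $\Delta_0$. By compactness again, there is $a>0$ with the following property. For each square $P\subset R$ of side $4a$ centred in $S^1\times[0,1]$, each window contains an open interval of angles $\theta$ such that $P\times\{\theta\}$ lies in some $G_\alpha$.

Take a partition of unity $\kappa_l$ on $S^1$ with supports in intervals $(x_l-a,x_l+a)$, and an odd integer $m>10/a$. For $0\le i<m$, choose an angle $\theta_{il}$ in the $i$-th window as above, for the square centred at $(x_l,1-i/m)$. Take these angles distinct modulo $2\pi$. Let $\psi_{il}(\theta)$ increase from $0$ to $1$ in a tiny interval about $\theta_{il}$. For a tiny $\eta>0$ put
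\[
h(x,\theta)=1+\eta\theta-\frac{1+\eta m\pi}{m}\sum_{i,l}\kappa_l(x)\psi_{il}(\theta),\qquad 0\le\theta\le m\pi .
\]
Then $h(x,0)=1$ and $h(x,m\pi)=0$. Also $h(x,\theta+2\pi)<h(x,\theta)$, because every interval of length $2\pi$ contains a window. So the graph $r=h(x,\theta)$ is embedded in $R\times\partial D^2$. Linear interpolation isotopes it to the product of $S^1$ with a helix. We may thus replace the part of $S$ in the block by this graph, which is positive where $\partial_\theta h>0$.

Consider the part of the graph over a very thin ellipse with axis $[x_l-a,x_l+a]\times\{\theta_{il}\}$. Choose $\psi_{il}$ so steep that the support of $\kappa_l\psi_{il}'$ lies inside this ellipse. Doing this in all blocks, we get disjoint discs $W_1,\dots,W_k$, outside whose interiors $S$ is positive.

Put $\beta_j=\partial W_j$. The two ends of the axis cut $\beta_j$ into two arcs, each with embedded shadow, one of which lies at larger values of $\theta$ than the other. That arc leaves both ends in the direction of increasing $r$. Modifying a square of side $2a$, choose a disc $O_j$ with analytic boundary that contains the shadow of $W_j$ and whose boundary meets it only at the two ends. Then $W_j$ lies in a thin box $O_j\times(\text{interval})$ inside some $G_\alpha$, and these boxes are disjoint.

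Carry the boxes to $Q'$ along the paths of Step 2. Number them according to the $t$-interval of $G_\alpha$, and within one $G_\alpha$ according to $\theta$, so that they occur in increasing order along every line of $Q'$. Linear interpolation of $t$ keeps them disjoint and moves them into disjoint slabs $E_0\times I_j$, with $I_1<\dots<I_k$. We perform this motion while advancing into $\hat E_0$. We call the two arcs of $\beta_j$ \emph{upper} and \emph{lower} according to their $t$-coordinate.

\medskip
\emph{Step 4. Changing the shadows.} The leaf coordinates of $\hat E_0\cup B$ range over a disc. In it choose parallel strips that start from the $I_j$, pass through thin product neighbourhoods of $E_1$ and $E_2$, and end on a level $y=y_0$ near $1$. In the $j$-th strip we can insert any finite number of plugs on parallel copies of the $E_i$, and cross them in any order along an embedded zigzag path. A first plug translates $O_j$ into $\Delta_0$. By Lemma 2.5, we can then carry the $j$-th box along an embedded tube to the level $y_0$, with holonomy as close as we like to any univalent map $O_j\to\operatorname{int}\Delta$. Push $W_j$ along with its box. This is an isotopy of $S$, which leaves behind a cylinder over $\beta_j$.

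Identify $O_j$ conformally with the unit disc, so that the two ends are $\pm1$ and the upper arc leaves them upwards. For $b>1$, the map
\[
\phi_b(z)=\frac{4(b^2-1)z}{b^2-z^2}
\]
is univalent near the closed unit disc and bounded by $4$ on it. As $b\to1$ it tends to $0$ away from $\pm1$. At $z=\pm(1+(b-1)w)$ it tends to $\pm4/(1-w)$. Hence the images of the upper and lower arcs converge to the upper and lower halves $\Gamma_+$ and $\Gamma_-$ of the pair of circles $|z\mp2|=2$. The convergence is smooth away from $0$.

Fix small numbers $\varepsilon_1>\dots>\varepsilon_k>0$, and let $\varepsilon$ be less than half of each gap between them. We give the $j$-th tube a holonomy close to $\phi_b+i\varepsilon_j$, with $b$ so close to $1$ that the two arcs lie within $\varepsilon$ of $\Gamma_\pm+i\varepsilon_j$.

\medskip
\emph{Step 5. Moving the curves onto $A$.} Near $\Gamma_\pm$, the map $J$ has an inverse branch that takes $\Gamma_\pm$ into $\{1\le|u|<4.3,\ \pm\im u\ge0\}$. Its values lie in $\operatorname{int}A$, since $|u\mp1|^2/|u|=|z\mp2|\ge2$ on both circles. The two branches agree near $z=\pm4$ and are different near $z=0$. Using them on the upper and lower arcs, we lift the shadow of $\beta_j$ to an essential simple closed curve in $A$. Place this curve in $A+s_j$, where $s_1<\dots<s_k$ are very small.

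We claim that two points of the link $\bigcup\beta_j$ with the same shadow have the same $t$-order in this new position as on the level $y_0$. This is clear if their lifts agree. Otherwise their lifts are $u$ and $1/u$, with $\im u>0$. The first point then lies on the upper arc of some $\beta_i$, and the second on the lower arc of some $\beta_j$. In the new position the first is higher, by (R3). Also $\varepsilon_i-\varepsilon<\im z<\varepsilon_j+\varepsilon$, so $i\ge j$. Hence the first is higher on the level $y_0$ as well. Linear interpolation of $t$ is therefore an isotopy of the link with constant shadow. We perform it as $y$ runs from $y_0$ to $1$.

Choose $5>\rho_1>\dots>\rho_k>4.5$. Let $A_j\subset A+s_j$ be the annulus between $\beta_j$ and the circle $|u|=\rho_j$. The shadow of this circle is an ellipse. So the circle bounds a transverse disc $D_j$ in the face $y=1$, which rises steeply from its boundary and passes above all the translates of $A$. If $D_1$ is the highest, $D_2$ the next, and so on, the discs $A_j\cup D_j$ are disjoint. By (F1) we may replace the $W_j$ by these discs, joined to the level $y_0$ by the trace of the link. Finally push the interiors of the $D_j$ slightly into $B$, off $\hat T$.

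\medskip
\emph{Step 6. Crossing the solid tori.} Extend the annuli $A+s_j$ to parallel sections $T_j$ of $\partial\hat T\to T$, with one twist along $\gamma$ relative to $V$. Form the Inoue sum along $\hat T$ with this framing, and call the result $M^*$. The $T_j$ bound disjoint parallel copies of $V(c_0)$ in the new piece, and $A_j$ is a longitudinal annulus in $T_j$. So in $M^*$ we can isotope $A_j$ rel boundary to the closure of $T_j\setminus A_j$.

The resulting surface consists of transverse pieces and the cylinders over the $\beta_j$. Along $|u|=\rho_j$, the pieces $D_j$ and $T_j\setminus A_j$ lie on opposite sides of the shadow. Along $\beta_j$, the piece $T_j\setminus A_j$ lies on the side where $W_j$ lay. Indeed, near $z=4$ both lie towards smaller $|z|$. By (F2), a small perturbation gives a transverse surface $S'$.

We have shown that $S'$ is isotopic to $S$ in $M^*$. The isotopy misses all compact leaves, including those of the plugs, and it misses the box and the transverse tori of the second reservoir. Transport the foliation by an ambient isotopy that takes $S'$ to $S$ and is supported away from these sets. By Lemma 2.3(b), $M^*$ is diffeomorphic to $M$ by the identity outside $U$. We obtain a good foliation of $M$ transverse to $S$, with its new compact leaves in $U$. Up to isotopy it agrees with the old one outside $U$, so it has the same Euler classes.
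\end{proof}

\noindent\emph{Remark 1}: The foliations in this proof are changed only near closed transverse tori. Some such global operation is to be expected. By Brunella's stability theorem [6], a single compact leaf with finite holonomy forces all leaves to be compact, which leaves little freedom for changes inside a ball.

\section{Proof of Theorem 1.1}

We first explain how to prescribe the twisting form. The separation argument goes back to Sullivan [19].

\begin{lem}
Suppose that a good foliation has a nonempty closed transverse surface. Then, for every closed real $3$-form $H$, it is induced by an $H$-integrable generalized complex structure of type one.
\end{lem}

\begin{proof}
Let $\mathcal E=\ker dz\subset TM\otimes\C$, and let $d_{\mathcal E}:\Gamma(\Lambda^2\mathcal E^*)\to\Gamma(\Lambda^3\mathcal E^*)$ be the induced differential. By [13], the bundle
\[
\{X+\xi:\ X\in\mathcal E,\ \xi|_{\mathcal E}=i_X\epsilon\}
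\]
defines the required structure if $d_{\mathcal E}\epsilon=-H|_{\mathcal E}$ and $\im\epsilon|_F>0$.

Let $\alpha$ be a current, locally $a\,dz$, such that $d\alpha$ is a nonnegative measure times $i\,dz\wedge d\bar z$. We claim that $\alpha=0$. The hypothesis implies that $a$ depends only on $z$, so $\alpha$ restricts to transversals. By Stokes' theorem, $d\alpha$ vanishes on the closed transverse surface. Its support is saturated, and so lies in the compact leaves. Off these leaves $\alpha$ is holomorphic and invariant under holonomy. It vanishes near a contracting loop, and hence everywhere off the compact leaves. Locally $a$ is then a combination of derivatives of a Dirac mass. For such $a$, the derivative $\partial a/\partial\bar z$ is a measure only if $a=0$. This proves the claim.

Since $\mathcal E+\bar{\mathcal E}=TM\otimes\C$, the operator $d_{\mathcal E}$ has surjective symbol, and so has closed range. The dual of $\Gamma(\Lambda^3\mathcal E^*)$ consists of the currents $a\,dz$, and those that annihilate the range are closed. By the claim, $d_{\mathcal E}$ is onto.

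Suppose that $\ker d_{\mathcal E}$ misses the open convex cone $\{\im\epsilon|_F>0\}$. The Hahn--Banach theorem gives a nonzero positive measure $\nu$ with $\im\int\epsilon|_F\,d\nu=0$ on the kernel. The kernel is a complex subspace, so $\int\epsilon|_F\,d\nu$ vanishes on it. By the open mapping theorem, this functional factors through $d_{\mathcal E}$. This gives a current $\alpha=a\,dz$ with $d\alpha$ positive and nonzero, contrary to the claim.

So there is $\epsilon_0\in\ker d_{\mathcal E}$ with $\im\epsilon_0|_F>0$. Solve $d_{\mathcal E}\epsilon_1=-H|_{\mathcal E}$, and add a large multiple of $\epsilon_0$ to $\epsilon_1$.
\end{proof}

Call a pair of classes $(f,n)$ \emph{primitive} if the map $(f,n):H_2(M;\Z)\to\Z^2$ is onto. The following is our model.

\begin{prop}
For each $g\ge13$ there are a closed simply connected non-spin $4$-manifold $Z$ of signature zero and an integer $m$ with the following property. For every $k\ge0$, the manifold
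\[
Z\,\#\,k(S^2\times S^2)\,\#\,(m+k)(S^1\times S^3)
\]
has Euler characteristic $-4g-4$ and carries a good foliation without compact leaves. Its pair $(f,n)$ is primitive, and it has two reservoirs in disjoint graph neighbourhoods.
\end{prop}

\begin{proof}
View a surface as a sphere with handles, with standard curves $a_i,b_i$ on the $i$-th handle. Given M\"obius maps $g_i$ conjugate to $z\mapsto\lambda z$, form the flat $\C P^1$-bundle that is trivial over the planar part and has holonomy $g_i$ along both $a_i$ and $b_i$. A fixed point lifts a curve to a loop in a leaf. We lift $a_i$ and its parallel copies at one fixed point of $g_i$, and $b_i$ at the other. We take $V(b_i)$ very thin, so that the solid tori are disjoint. By sliding along the leaves, we can place any round annulus in $T(a_i)$ whose radii have ratio less than $|\lambda|$ in a single fibre.

Let $X$ be such a bundle in genus $g$, with fibre coordinate $z$, chosen as follows.
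\begin{itemize}
\item $g_1=g_2$ fixes $\pm2$. Let $\delta$ be a band sum of $a_1$ and $a_2$ with holonomy $g_1^2$. These three curves are lifted at $z=2$.
\item $g_3$ fixes $10$ and $\infty$, and $g_4$ fixes $-10$ and $\infty$.
\item $g_5,\dots,g_8$ have lifts to $SL_2(\C)$ of trace $\tau=e^{L/2}+e^{-L/2}$, with $\operatorname{tr}g_5g_6=\tau$ and $\operatorname{tr}g_7g_8=-\tau$. Such pairs exist. They have no common fixed point, because $3\tau^2\mp\tau^3\ne4$. Let $c$ and $c'$ be the corresponding band sums of $a_5,a_6$ and of $a_7,a_8$. They have holonomy $\lambda$, and thin solid tori disjoint from the others.
\item Handles $9$ to $12$ repeat handles $1$ to $4$. The remaining $g_i$ are arbitrary conjugates of $z\mapsto\lambda z$.
\end{itemize}
Let $X'$ be such a bundle in genus two, with fibre coordinate $u$, where $g_1'$ fixes $\pm1$ and $g'_2$ fixes $0$ and $\infty$. Let $\delta'$ be a parallel copy of $a_1'$, lifted at $u=1$.

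Put $w=(z-2)/(z+2)$ and $v=(u-1)/(u+1)$. Then $z=J(u)$ means $w=v^2$. On $A$ we have $1/6<|v|<6$ and $|\arg v|<\pi$. Near $\delta$ we have coordinates $(s,y,w)\sim(s+1,y,\lambda^2w)$. For a function $s_0$ with $s_0(|\lambda v|)=s_0(|v|)+1$ and a small $\varepsilon>0$, let
\[
C=\{(s_0(|v|)+\varepsilon\sin\varphi,\ -\varepsilon\cos\varphi,\ v^2)\},\qquad \varphi=\arg v-s_0(|v|)\im L .
\]
This is an embedded transverse copy of $\C^*/\lambda$, and different choices of $s_0$ give isotopic tori. For $s_0=\log|v|/\log|\lambda|$, it is the product of $S^1$ with a $(2,\pm1)$ torus knot, which is an unknot. We use instead a function $s_0$ that vanishes on $[1/6,6]$.

Form the sum of $X$ and $X'$ along $C$ and $T(\delta')$, identified by $v$. Choose the framings compatible with the $S^1$-factors, and so that the two unknot exteriors glue to $S^3$. Topologically, the sum then glues the exterior of $\delta$ to the exterior of $\delta'$. Attach a second copy of $X'$ in the same way, using handles $9$ and $10$. Finally form Inoue sums along the tori of all the $a_i$ and $b_i$ in the three bundles, of $c$ and $c'$, and of $k$ parallel copies of $a_{13}$.

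By Lemma 2.3(a), each Inoue sum performs surgery on its loop and adds a summand $S^1\times S^3$. The surgeries on the $a_i$ and $b_i$ make the three bundles simply connected. All other loops involved are then null-homotopic, so each further surgery or gluing adds an $S^2$-bundle over $S^2$ as a summand. We show below that $(f,n)$ is primitive. Then $w_2\equiv f+n$ is nonzero, and these bundles may be taken to be trivial. This gives the stated diffeomorphism type. The invariants $\chi$ and $\sigma$ are additive under sums along tori.

The group generated by $g_3$ and $g_4$ contains a nontrivial group of translations invariant under multiplication by $\lambda^{\pm1}$. This group is dense in $\C$, since $\lambda$ is not real. As $g_1$ moves $\infty$, all leaves of $X$ are dense. Every leaf of $X'$ meets $T(\delta')$, and every leaf of $I$ meets $T(c_0)$. Hence all leaves of the sum are dense, and the foliation is good.

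We next check primitivity. On a fibre sphere, $(f,n)=(0,2)$. Over the pair of pants bounded by $a_5,a_6,c$, choose a section that misses the thin tori and is bounded by the push-offs of the three curves $\gamma$. Cap it with meridian discs of parallel copies of $V(c_0)$. This gives a closed surface $x$, and $a_7,a_8,c'$ give a surface $x'$ in the same way. The framing $\partial_y$ of $F$ extends over the caps. So $f\cdot x=f\cdot x'=-1$, the Euler characteristic of the pair of pants.

To compute $n$, trivialize $N$ along each curve $\gamma$ by the holomorphic field of its torus. Each cap contributes $\pm1$. Over the pair of pants, $N$ is the inverse square of the tautological line bundle of the flat $SL_2(\C)$-bundle. The boundary trivialization $e^{Ls}\partial_z$ has a square root exactly when the boundary holonomy has trace $+\tau$. Hence $n\cdot x$ and $n\cdot x'$ have opposite parities. The values of $(f,n)$ on $x$, $x'$ and the fibre therefore generate $\Z^2$.

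It remains to find a reservoir; the second one is found in the same way. Let $B$ be the product of $\Delta$ with a small square of the base beside $\delta$. Up to rescaling, its coordinate $t$ is $s$, and its last face lies at $y=-2\varepsilon$. Embed $A$ in this face with height $\varepsilon\sin\arg v$. The inequality in (R3) holds, since $u\mapsto1/u$ is $v\mapsto-v$, and $\im u>0$ means $0<\arg v<\pi$. The $y$-segments from this copy of $A$ to $A\subset C$ are disjoint. They miss the rest of $C$, because $\arg v\ne\pi$.

Since $A$ is contractible in $C$, this band of leafwise arcs continues through the sum to a push-off of $A\subset T(\delta')$, which we place in one fibre of $X'$. Continue it over an arc of the base to $A\subset T(a_2')$, and through the Inoue sum to the boundary of a copy of $V(c_0)$. Drag this boundary back along a slightly wider band until $A$ reaches the face of $B$. The resulting solid torus $V$ satisfies (R3).

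For $E_1$ and $E_2$, take the tori of parallel copies of $a_3$ and $a_4$, with $\Delta$ in one fibre, and drag $\Delta$ over disjoint arcs of the base into $B$. For $E_0$, take the torus of a parallel copy of $a_2'$, and drag a small disc near $u=4$ to the first face of $B$, along a leafwise path beside the band. Its field is $u\partial_u=\sqrt{z^2-4}\,\partial_z$, which is not polynomial. The union of $B$, $V$, the three solid tori bounded by the original $E_i$, and the three connecting tubes collapses to a graph, because $V$ collapses onto $A\subset B$. So the reservoir lies in a graph neighbourhood.
\end{proof}

We need three theorems of Wall. Closed simply connected $4$-manifolds with isomorphic intersection forms become diffeomorphic after adding enough copies of $S^2\times S^2$ [23]. If $Z$ is such a manifold with indefinite form, every automorphism of the form of $Z\#(S^2\times S^2)$ is induced by a diffeomorphism [22]. The orthogonal group of a unimodular lattice with $b^\pm\ge2$ is transitive on primitive characteristic vectors of a given square [21].

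\begin{lem}
Let $Z_1$ and $Z_2$ be closed simply connected non-spin $4$-manifolds with the same $\chi$ and $\sigma$. The following holds for all large $k$. Let $(f_i,n_i)$ be a primitive pair on $Z_i\#k(S^2\times S^2)$ with $f_i+n_i$ characteristic and $n_i^2=0$. If $f_1^2=f_2^2$ and $f_1n_1=f_2n_2$, then some orientation preserving diffeomorphism carries one pair to the other.
\end{lem}

\begin{proof}
By the first two theorems, it suffices to find an isometry of the lattices. Drop the index, call the lattice $\Lambda$, and put $c=f+n$. There is a primitive isotropic sublattice of rank $k$. Its part orthogonal to $c$ and $n$ maps to $\Lambda/\langle c,n\rangle$ with rank at least $k-4$ modulo every prime. So for $k\ge5$ there is an isotropic vector $v$, orthogonal to $c$ and $n$, such that $c,n,v$ are part of a basis.

By unimodularity, choose $e$ with $e\cdot c=0$ and $e\cdot n=e\cdot v=1$, and choose $e'$ with $e'\cdot c=1$ and $e'\cdot n=0$. Since $c$ is characteristic, $e^2$ is even. Adding multiples of $v$, we arrange that $e^2=0$ and $e'\cdot e=0$. Then
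\[
\Lambda=\langle n,e\rangle\oplus\Lambda',\qquad c=(f\cdot n)e+c',
\]
where $c'\in\Lambda'$ is characteristic and has square $c^2$. It is primitive, because $e'\in\Lambda'$ and $e'\cdot c'=1$. Thus $\Lambda'$ is odd and indefinite, so it is determined by its rank and signature. The third theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
That (1) implies (2) is part of [7]. Consider the following conditions on $f,n\in H^2(M;\Z)$:
\begin{equation}\tag{$*$}
f+n\equiv w_2 \pmod 2,\qquad n^2=0,\qquad f\cdot n=\chi,\qquad f^2=3\sigma .
\end{equation}
For a splitting $TM=F\oplus N$ we have $p_1=f^2+n^2$, so its Euler classes satisfy $(*)$ exactly when $n^2=0$. For a foliation this holds by Bott's argument [4]. Indeed, given local submersions $z_i$ and a partition of unity $\kappa_j$, the forms $\sum_j\kappa_j\,d\log(dz_j/dz_i)$ define a connection on $N$. Its curvature is divisible by $dz_i$, and so has square zero.

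Next we show that $(*)$ has a solution if and only if condition (3) holds. Given a solution, the classes $f\pm n$ are characteristic with squares $3\sigma\pm2\chi$. These squares are congruent to $\sigma$ modulo $8$, which gives the congruences. If the form is definite, $n$ is torsion and $\chi=0$.

Conversely, assume condition (3). If the form is definite, it is diagonal by Donaldson's theorem [8], and its rank is divisible by $4$. Take $n=0$, and let $f$ be a lift of $w_2$ whose coordinates repeat $(3,1,1,1)$. If the form is indefinite, choose a primitive isotropic class $n_0$ and a lift $c$ of $w_2$ with $c\cdot n_0=2$. Adding $2n_0$ to $c$ raises $c^2$ by $8$, so we can arrange that $c^2=3\sigma+2\chi$. Take $n=(\chi/2)n_0$ and $f=c-n$.

Oriented plane bundles are determined by their Euler classes. By Lemma 3.1, it therefore remains to show that \emph{every solution $(f,n)$ of $(*)$ comes from a good foliation of $M$ with a transverse torus.}

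We first realize $\chi$ and $\sigma$. Put $s=-\sigma/2$, an integer congruent to $\chi/2$ modulo $2$. Let $Z_0$ be an $S^2$-bundle over $S^2$ with a section $x$ of square $s$, and let $\varphi$ be dual to the fibre. Represent $2x$ by a connected embedded surface $S$. The group $\pi_1(Z_0\setminus S)$ is generated by finitely many meridians, and adding a suitable tube to $S$ identifies any two of them. So we may assume that this group is $\Z/2$. The double cover $\tilde Z_0$ branched along $S$ is then simply connected. Taking $g$ large and adding trivial handles to $S$, we arrange that
\[
\chi(S)=2\chi_0-\chi,\qquad\text{where }\chi_0=-4g-4 .
\]

Let $Z$ be as in Proposition 3.2, with the pair $(f_0,n_0)$ given by $k=0$. On $Z\#Z_0$, the pair
\[
\bigl(f_0+2s\varphi,\ \ n_0+(\chi_0-\chi/2)\varphi\bigr)
\]
is primitive, has characteristic sum, and has the same products as $(f_0,n_0)$. By Proposition 3.2 and Lemma 3.3, for all large $k$ it is the pair of Euler classes of a model foliation on
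\[
Z\,\#\,Z_0\,\#\,k(S^2\times S^2)\,\#\,(m+k+1)(S^1\times S^3).
\]
Its values on $S$ are $4s=S\cdot S$ and $2\chi_0-\chi=\chi(S)$. So $S$ satisfies the numerical hypothesis of Theorem 2.6.

Consider the double cover branched along $S$ that is trivial outside the summand $Z_0$. Isotope $S$ off the graph neighbourhoods $U_1$ and $U_2$ of the two reservoirs. Pushing $S$ across some $1$-handles of $U_2$, we can make the cover trivial over $U_2$. Apply Theorem 2.6 with the first reservoir. The surface $S$ is now transverse, so the foliation lifts to the cover
\[
\tilde M=\tilde Z_0\,\#\,2Z\,\#\,2k(S^2\times S^2)\,\#\,p(S^1\times S^3),\qquad p=2(m+k+1).
\]
We have $\chi(\tilde M)=2\chi_0-\chi(S)=\chi$ and $\sigma(\tilde M)=-\frac12S\cdot S=\sigma$. Every dense leaf meets $S$, so its preimage is connected and dense. Hence the lifted foliation is good. Its compact leaves lie in the preimage of $U_1$, which is a graph neighbourhood, and it has a reservoir in a lift of $U_2$. Its pair of Euler classes is primitive, as one sees on a copy of $Z$. This pair satisfies $(*)$, since it comes from a foliation.

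We now turn to $M$. Choose $p$ disjoint loops that include generators of $\pi_1(M)$ and at least two trivial loops, all further loops being trivial. Let $M^\circ$ be their exterior. Surgery on them gives a simply connected manifold $Z_M$. The classes $f$ and $n$ extend from $M^\circ$ to $Z_M$. The extensions vanish on the belt spheres, are unique up to adding duals of belt spheres, and have the same products as before. Adding such duals to $f$, we make $f+n$ characteristic. On two of the trivial loops use the twisted framing, and add the dual of one belt sphere to $f$ and of the other to $n$. This makes the pair primitive.

The manifolds $Z_M\#p(S^1\times S^3)$ and $\tilde M$ have the same $\chi$ and $\sigma$. When $k$ increases by one, the simply connected part of each gains two copies of $S^2\times S^2$. By Lemma 3.3, for large $k$ there is a diffeomorphism between them that matches the two pairs.

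The topological statement of Lemma 2.3(a) shows that $Z_M\#p(S^1\times S^3)$ is obtained from $M$ by surgery on $p$ tori, one near each loop. Conversely, $M$ is obtained from $\tilde M$ by surgery on the $p$ dual tori. These have trivial normal bundles and lie in the pieces $(D^2\times S^2)\#(S^1\times S^3)$, on which both Euler classes vanish. So they satisfy the numerical hypothesis of Theorem 2.6. After an ambient isotopy they miss the graph neighbourhoods that contain the reservoir and the compact leaves.

By Theorem 2.6 we may assume that the dual tori are transverse. Lemma 2.2(a) now gives a good foliation of $M$, and parallel copies of these tori remain transverse to it. Its Euler classes agree with $f$ and $n$ on $M^\circ$, and hence on $M$.
\end{proof}

\begin{proof}[Proof of Corollary 1.2]
If $M$ is simply connected, then $\chi\pm\sigma=2+2b_2^\pm$. The congruences say that $b_2^+$ and $b_2^-$ are odd, and the form is then indefinite. If $M$ is hyperbolic, then $\sigma=0$ and $\chi>0$. The congruences say that $4$ divides $\chi$. In that case $b_2\ge2$, so the form is again indefinite.
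\end{proof}

\begin{proof}[Proof of Corollary 1.3]
In both cases $\chi=\sigma=0$.
\end{proof}

The condition on definite forms in Theorem 1.1 is an obstruction to integrability, as the following example shows.

\begin{ex}
Let $M=4\,\C P^2\#(S^1\times S^3)$, so that $\chi=\sigma=4$. The characteristic classes $(3,3,1,1)$ and $(1,1,1,1)$ have squares $3\sigma+2\chi$ and $3\sigma-2\chi$. By the theorem of Hirzebruch and Hopf [14], $M$ has an oriented plane field. It therefore has an almost generalized complex structure of odd type [7, Proposition 3.2]. By Theorem 1.1 it has no integrable one, for any $H$.
\end{ex}

\noindent\emph{Remark 2}: Theorem 1.1 prescribes the bundles $F$ and $N$ up to isomorphism. The proof does not control the finer homotopy invariants of the plane field, and we make no claim about them.

\end{document}
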